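# On the length conjecture for alternating and fibered knots

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the length conjecture of Agarwal, Gang, Lee and Romo, to all orders and for every inserted link, for every hyperbolic knot that is alternating or fibered. The volume conjecture for these knots is obtained along the way. For an arbitrary hyperbolic knot, we reduce both conjectures to a single upper bound on colored Jones polynomials with insertions.

## 1. Introduction

Let $\mathcal K\subset S^3$ be a hyperbolic knot with exterior $M$. The volume conjecture [Kas, MM] asserts that the normalized colored Jones polynomials satisfy
$$\lim_{N\to\infty}\frac{2\pi}{N}\log\left|J'_N(\mathcal K;e^{2\pi i/N})\right|=\mathrm{Vol}(M).\tag{1}$$
Saddle point analysis has established this for knots with few crossings and for twist knots; see, e.g., [Oht, CZ]. The subleading terms are expected to be those of a state integral [AK, DG].

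The *length conjecture* of [AGLR] predicts that the same polynomials see the entire hyperbolic structure. One inserts a link $L\subset M$ of color $2$ and divides by $J_N(\mathcal K)$. The ratio should converge to a product of traces of the holonomy, which record the complex lengths of geodesics. Its full expansion should be that of the state integral with the 3d quantum trace [PP, GY1] of $L$ inserted. This was checked to low order for the figure-eight knot in [AGLR]. Panitch and Romo [PR] proved a Dehn-filled version to first order for twist knots with at least six full twists. Our main result is the following.

**Theorem 1.1** (See Theorem 6.2). *Let $\mathcal K$ be a hyperbolic knot that is alternating or fibered. Then (1) holds. Moreover, for every framed link $L\subset M$, the ratio*
$$\left.\frac{J_{N,2}(\mathcal K\cup L;q)}{J_N(\mathcal K;q)}\right|_{q=e^{2\pi i/N}}$$
*has an asymptotic expansion in $\hbar=2\pi i/N$. This expansion agrees to all orders with the normalized state integral with insertion $\mathrm{Tr}_{\mathcal T}(L)$, expanded at the geometric saddle point.*

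This includes all hyperbolic twist knots and all hyperbolic knots with at most eight crossings. The hypothesis on $\mathcal K$ enters in only one lemma, and the rest of the argument gives:

**Theorem 1.2** (See Theorem 6.1). *The same conclusions hold for every hyperbolic knot whose colored Jones polynomials with insertions satisfy the upper bound (2) below.*

For a general knot, no contour is known that reduces the state sum to its geometric saddle point, and we do not look for one. We prove three statements on the exponential scale instead:

- Some insertion grows at least at the rate of the volume.
- No insertion grows faster.
- An insertion vanishing to high order at the geometric representation grows more slowly.

A maximum principle and infinitesimal rigidity then give the expansion.

Several ideas are borrowed. The lower bound pairs a skein-theoretic form of the state sums of Kashaev and Baseilhac–Benedetti [BB] with the integrals of [AK]. The upper bound uses the form of Kuperberg's invariant developed in [CGPT]. It also transfers an efficient triangulation from one manifold to covers of another, as in work on stable complexity and simplicial volume [FFM, FLPS]. The third step compares the levels $N$ and $N+1$, as suggested by the cocycle of Garoufalidis and Zagier [GZ].

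### Organization of the paper

Section 2 states the conjecture and sets up the algebra of insertions. Sections 3 and 4 prove the lower and upper bounds, and Section 5 localizes at the geometric representation. Section 6 proves the main theorems, and Section 7 records what remains open. Appendix A collects facts on the quantum dilogarithm.

## 2. Statement of the length conjecture

Throughout, $C$ denotes constants independent of $N$. The *mass* of a linear combination is the sum of the absolute values of its coefficients. We write $\mathfrak v=\mathrm{Vol}(M)/2\pi$, $D$ for the Bloch–Wigner function, $v_3=D(e^{i\pi/3})$, and $(q)_k=\prod_{j=1}^k(1-q^j)$.

### 2.1. Colored Jones polynomials

We use the Kauffman bracket conventions of [PR], with $A=e^{\hbar/4}$ and $q=A^4$. Let $\phi_N(L)$ be the value of the Laurent polynomial $J_{N,2}(\mathcal K\cup L)/J_N(\text{unknot})$. If $\mu$ is a meridian, then $\phi_N(\mu\cup L)=2\phi_N(L)$. Up to sign, $\phi_N$ is computed by the $U_q(\mathfrak{sl}_2)$-modules $V_N$ and $V_2$ [KM].

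Let $\rho:\pi_1M\to \mathrm{SL}_2(\mathbb C)$ be the discrete faithful representation with $\mathrm{tr}\,\rho(\mu)=-2$. The choice between $\rho$ and $\bar\rho$ is an orientation convention, fixed in Lemma 5.3. The character scheme is smooth at $\rho$, with local coordinate $\mathrm{tr}\,\mu$ [Por].

### 2.2. State integrals

Let $\mathcal T$ be an ideal triangulation whose state integral has a nondegenerate saddle point with holonomy $\rho$. Formal Gaussian integration at that point defines
$$\psi_{\mathcal T}(L)=Z_\hbar(\mathcal T;\mathrm{Tr}_{\mathcal T}L)/Z_\hbar(\mathcal T)\in\mathbb C[[\hbar]],$$
a linear functional on the skein module $\mathrm{Sk}(M)$ [AGLR, PP, GY1]. We choose the square roots of the shapes to correspond to the lift $\rho$. This choice does not affect even links.

**Conjecture 2.1** ([AGLR]). *For every even link $L$, $\phi_N(L)/\phi_N(\emptyset)$ is asymptotic to $\psi_{\mathcal T}(L)$.*

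To *mark* a $0$-framed component $\gamma$ of a link is to replace it by $\gamma+\mathrm{tr}\,\rho(\gamma)\,\emptyset$. Call a functional $\psi:\mathrm{Sk}(M)\to\mathbb C[[\hbar]]$ *localized* if $\psi(\mu^j)=2^j$ for all $j\ge0$, and the order of $\psi$ on links with $k$ marks tends to infinity with $k$, uniformly in the link.

**Lemma 2.2.** *The functional $\psi_{\mathcal T}$ is the only localized functional.*

*Proof.* The quantum trace sends $\mu^j$ to $(\hat m+\hat m^{-1})^j$, where $\hat m$ is the meridian monomial with the appropriate sign [GY2]. It acts as $1$ in the state integral, so $\psi_{\mathcal T}(\mu^j)=2^j$.

The quantum trace is a state sum in which different components interact in pairs, through $R$-matrices and powers of $A$. Each interaction is $1+O(\hbar)$. In the coefficient of $\hbar^i$, all but $2i$ marked components therefore contribute their classical value, which vanishes at the saddle point. Wick's formula gives $\psi_{\mathcal T}=O(\hbar^{k/2})$ on links with $k$ marks.

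For uniqueness, let $F_s$ be spanned by $\hbar^i$ times links with $k$ marks, where $3i+k\ge s$. The error in a crossing change is divisible by $\hbar$ and has lost at most two marks. So crossing changes are trivial in $F_s/F_{s+1}$.

Now $\mathrm{Sk}(M)/\hbar$ is the ring of the character scheme [PS]. In it, a marked knot is a multiple of $\mu-2$ plus terms with two marks. This identity follows from finitely many skein moves and crossing changes, so it persists modulo $F_{s+1}$ beside other components. Hence $F_s$ and the powers of $\mu$ span $\mathrm{Sk}(M)$ for every $s$. ∎

### 2.3. The algebra of insertions

Write $\mathcal K$ as the closure of a braid $\beta$ on $g$ strands. Let $\mathcal A$ be the loop algebra, or stated skein algebra, of the $g$-punctured disc [BR, Fai], with the loop around each puncture set equal to $2$. Its coefficients are rational functions of $A$ regular at $1$. It is generated by the entries of $g$ monodromy matrices, and $\mathcal O=\mathcal A/\hbar$ is the coordinate ring of $g$-tuples in $\mathrm{SL}_2(\mathbb C)$ with trace $-2$.

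The quantum group acts on $\mathcal A$, and the invariants are spanned by links. We extend $\phi_N$ by projecting to invariants. Up to a phase, $\phi_N(a)$ is the quantum trace of $\beta a$ on $V_N^{\otimes g}$, divided by $[N]$ before specializing $q$.

Fix a finite generating set of *letters*, which we enlarge when convenient. We only use words $w$ of length $|w|\le\delta N$, with $\delta$ small. We need three facts.

**(P1)** The functional $\phi_N$ is invariant under the quantum group. It satisfies $\phi_N(ab)=\phi_N(b\,\sigma(a))$, where $\sigma$ is an automorphism lifting the Artin action of $\beta$. The *relators* $\sigma(a)-a$ cut out in $\mathcal O$ the scheme $\mathcal R$ of representations of $\pi_1M$ with $\mathrm{tr}\,\mu=-2$.

**(P2)** Moving one letter within a word of length $k$ produces an error of mass $O(k/N)$. In each term of the error, that letter and one other are replaced by boundedly many letters. This holds because commutators are divisible by $\hbar$. By (P1), a word containing a relator is equal under $\phi_N$ to such an error.

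**(P3)** Suppose a link, drawn with a fixed diagram of $\mathcal K$, has $O(k)$ extrema, $O(k)$ crossings with $\mathcal K$, and $O(k^2)$ other crossings. Then it is a combination, of mass at most $C^k$, of words of length $O(k)$.

Conversely, let $\Gamma\subset M$ be the rose formed by the $g$ meridians. The invariant part of a word of length $k$ is a sum of at most $C^k$ colorings of $\Gamma$, with colors $O(k)$ and a coupon of norm at most $C^k$.

Both statements in (P3) follow by multiplying norms in weight bases. A crossing of two copies of $V_2$ has norm $1+O(1/N)$, and the isomorphisms $V_j\otimes V_2\cong V_{j+1}\oplus V_{j-1}$ and their inverses have bounded norm for $j\le N/4$.

**Definition 2.3.** Put $\nu_N=e^{-N\mathfrak v}\phi_N$. Along an infinite set of integers, $\nu$ is *tempered* if there are $B,\delta>0$ such that
$$|\nu_N(w)|\le e^{o(N)}B^{|w|}\quad\text{uniformly for }|w|\le\delta N.\tag{2}$$
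It is *large* if there are words $w_N$ of length $o(N)$ with $|\nu_N(w_N)|\ge e^{-o(N)}$.

## 3. Triangulations and the lower bound

In this section we prove:

**Proposition 3.1.** *For every hyperbolic knot, $\nu$ is large along the primes.*

### 3.1. A triangulation of $S^3$

An *angle assignment* $\theta$ gives each tetrahedron three positive angles with sum $\pi$, one for each pair of opposite edges. Let $\theta_e$ be the total angle at an edge $e$, and let $\mathrm{Vol}(\theta)$ be the total volume of the corresponding ideal tetrahedra.

**Lemma 3.2.** *There is a triangulation of $S^3$ with no loop edges in which $\mathcal K$ is an edge path through all the vertices, with the following property. It has angle assignments with $\mathrm{Vol}(\theta)\to\mathrm{Vol}(M)$, with $\theta_e\to0$ on $\mathcal K$, and with $\theta_e\to2\pi$ strictly from below on every other edge.*

*Proof.* *The solid torus.* Write the cusp torus as a quotient of $\mathbb R^2$ with meridian $(1,0)$. Take $a$ large and $r\gg a$, and measure height so that the longitude has height $r$. The cusp lattice has index $r$ in a lattice with a basis of heights $a,a+1$ and first coordinates close to $\pm1/(2a+1)$.

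This gives $r$ points on the torus, labeled by their heights $i\in\mathbb Z/r$, and triangles $(i,i+a,i+2a+1)$ and $(i,i+a+1,i+2a+1)$. Layer on the tetrahedra $(i,i+a,i+a+1,i+2a+1)$, and then $(i,i+1,i+k,i+k+1)$ for $k=a,\dots,2$. Finally identify the two copies of each triangle $(i,i+1,i+2)$.

The result is a cyclic cover of a layered solid torus. It fills $M$ along the meridian, and the edges $(i,i+1)$ form its core. Call its edges *short*.

*The exterior.* Triangulate each Epstein–Penner polyhedron [EP] by coning from a vertex. Where two triangulations of a face disagree, insert flat tetrahedra at distinct points of the dual edge of the Ford spine. We do this before choosing $a$.

The barycentric dual of the triangulated torus consists of small convex hexagons with nearly horizontal sides. Perturb them into general position and project them to the spine, whose faces they cut into convex polygons. Dualizing gives a triangulation of $M$ with one vertex for each hexagon. Call its interior edges *long*. There are no loops, because the hexagons are small. The tetrahedra are:

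1. those of the polyhedra, and the flat ones;
2. $(u,u',u'',v)$, at each hexagon vertex;
3. $(u,u',v,v')$, where hexagon sides from the two sides of a face cross;
4. $(u,u',v,w)$, where a hexagon side crosses an edge of the spine, one for each triangle $(u,v,w)$ at $u$ in the dual face.

*The angles.* Give type 1 its geometric angles. In types 2–4, give a long edge the exterior angle of its polygon at the corresponding corner. All type 4 tetrahedra at one crossing get the same angles. In types 3 and 4, the pair containing $uu'$ gets $0$. Call these the *true* angles. Each long edge has total $2\pi$; a diagonal of a face receives $\pi$ at each end of its interval.

Define $\theta^0$ in the same way, after replacing the direction of every hexagon side by the horizontal. In the solid torus, let $\theta^0$ be $\pi$ on the two edges of span $a+1$ in the first layer, and of span $k$ in the later layers. An edge of span $2a+1$ receives $\pi$ from each of two tetrahedra of type 2. Thus $\theta^0$ is nonnegative, has volume $\mathrm{Vol}(M)$, and has total $0$ on $\mathcal K$ and $2\pi$ elsewhere.

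*The perturbation.* First move from $\theta^0$ toward the true angles. This fixes the totals of long edges and lowers those of span $2a+1$. At a greater rate, transfer angle from span $a+1$ to span $a$ in the first layer. At a still greater rate, transfer from span $k$ to span $1$ in the other layers. Transfer a little to the third pair of each layered tetrahedron. Now every short edge outside $\mathcal K$ has a strictly lower total.

It remains to add a much smaller variation that lowers every long edge and raises every angle whose true value is $0$. Suppose there is none. By Gordan's theorem there are weights $t_e\ge0$, zero on short edges and not all zero, with the following property. In each tetrahedron, every pair of opposite edges with positive true angle has minimal total weight.

Type 2 gives $t_{uv}=t_{u'v}$, and types 3 and 4 propagate this along each hexagon side. Type 4 then gives $t_{vw}\ge t_{uv}+t_{uw}$. Every triangle of a face is crossed from all three of its vertices, so its edges have weight $0$. The coned tetrahedra force the remaining weights to vanish, a contradiction. ∎

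### 3.2. Colored edge graphs

Let $N$ be an odd prime, and let $\zeta$ be the fourth root of $q$ of order $N$. The exponents of a Kauffman bracket are constant modulo $4$, so replacing $A$ by $\zeta$ does not change $|\phi_N(L)|$. We work at $\zeta$.

Take any triangulation of $S^3$ with $n$ tetrahedra and no loops. Fix pairwise independent vectors $\xi_u\in\mathbb C^2$ at its vertices. Let $m$ assign nonnegative integers to the edges, with vertex sums $M_u\equiv-2\pmod N$ and $M_u\ge2N-2$. Replace each edge $e$ by $m_e$ strands colored $V_2$. At $u$, multiply the strands into the quantum plane with generators $\mathsf x,\mathsf y$, and apply
$$\mathsf x^{aN+N-1}\mathsf y^{bN+N-1}\mapsto\xi_{u,1}^a\xi_{u,2}^b,\qquad\text{other monomials}\mapsto0.$$
This is a morphism for the small quantum group, and its first $N-1$ inputs pass through the projective module $V_N$. The modified trace [GPT] therefore gives a number $J(m)$, normalized to be $1$ on the unknot colored $V_N$. Braiding strands at a vertex changes $J$ only by a power of $\zeta$.

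A bundle of $N$ strands factors through the map from the Weyl module of weight $N$ to its dual. The image is the Frobenius twist of $\mathbb C^2$, which is transparent. Hence
$$J(m+Ne)=\pm\det(\xi_u,\xi_v)J(m)\qquad(e=uv).\tag{3}$$
Use (3) to extend $J$ to all integral $m$ with $M_u\equiv-2$.

Insert two extra strands joining the vertices of a tetrahedron in pairs, and apply the Kauffman relation. This gives $(X_0+X_1+X_2)J=0$. Here $X_i$ shifts $m$ by the $i$th pair of opposite edges and multiplies by $\pm\zeta^{\ell(m)}$, with $\ell$ affine and independent of $N$.

For different tetrahedra, the extra strands can be inserted and straightened independently. The commutation exponent of $X_i$ and $X'_{i'}$ is thus a function of $i$ plus a function of $i'$, and ratios commute. In one tetrahedron, flattened to a square, two arcs commute up to $\zeta^{\pm1}$ for each common endpoint, as in [Mul]. So the two pairs of sides commute, and the pair of diagonals commutes with them up to $\zeta^2$ and $\zeta^{-2}$.

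Call $-X_{i+2}^{-1}X_{i+1}$ the *shape* at pair $i$, and put $z=-X_2^{-1}X_1$ and $y=-X_2^{-1}X_0$. For the cyclic order given by one of the orientations of $S^3$, we obtain
$$y_jz_j=q^{-1}z_jy_j,\qquad P_jJ=0,\qquad P_j:=1-z_j-y_j\qquad(j=1,\dots,n).$$
Let $\Lambda$ be the lattice of shifts of monomials in the $z_j,y_j$. It preserves vertex sums, so its rank is at most $\#\text{edges}-\#\text{vertices}=n$. The monomials with zero shift commute. They therefore form a Lagrangian lattice $\mathcal L$, and $\Lambda$ has rank $n$.

The product $E_e$ of the shapes around $e$ lies in $\mathcal L$. We claim that
$$E_e=q^{-m_e+O(1)}.\tag{4}$$
By the commutation relations, $E_eq^{m_e}$ commutes with all monomials. So it equals $\pm\zeta^k$, with $k$ an affine function of the $M_u$. The sign is $+$, because at $\zeta=1$ the shapes are cross-ratios with product $1$. The Kauffman relation is homogeneous modulo $4$, so $4$ divides $k$ for every $m$. Thus $k/4=\sum a_uM_u+\text{const}$, with the $a_u$ all integers or all half-odd. As $\sum M_u$ is even, this is congruent modulo $N$ to a bounded integer, which proves (4).

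The functions satisfying (3) form a space of dimension $N^n$, so they are an irreducible representation of the quantum torus. Hence $J$ is a multiple of $\bigotimes\psi_j$, where $P_j\psi_j=0$. In the eigenbasis of $z_j$ this equation reads $\psi_j(q^{-1}t)=(1-t)\psi_j(t)$. Since $z_j^N$ is a fixed cross-ratio, we can normalize so that
$$|\psi_j(t)|=\exp\left(ND(t)/2\pi+o(N)\right).\tag{5}$$
Let $\|\cdot\|$ be the $\ell^2$ norm over a period. By (5), $J$ is concentrated where all shapes equal $e^{i\pi/3}$.

**Lemma 3.3.** $\|J\|=\exp(Nnv_3/2\pi+o(N))$.

*Proof.* Every loop-free triangulation is obtained from a single triangle by bubble moves, 2–3 moves and their inverses, without creating loops. (Use [BB], or subdivide barycentrically and use Pachner's theorem.) For the triangle, $J$ is the value of the unknot.

Consider a 2–3 move. The old function is the slice of the new one where the new edge has color $0$. Let $z$ be the shape at the new edge of one new tetrahedron. By (4) at the opposite edge, on this slice $z=q^{O(1)}z_1z_2$ for two old shapes $z_1,z_2$. The slice of color $k$ is obtained from $y^kJ=\prod_{i<k}(1-q^{-i}z)J$. By (5), the contribution $2v_3$ of the old tetrahedra is replaced by
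$$\max_{|t_i|=1}\big[D(t_1)+D(t_2)-D(t_1t_2)+D(t_3)\big]=3v_3.$$

Consider a bubble move. By (4) and (5), the new function is concentrated where the three new colors $a,b,c$ are close to $2N/3$. There $a+b+c=2N-2$, and the new vertex is a multiple of the Temperley–Lieb vertex, whose strands merge into the three old edges. Evaluating on monomials shows that the multiple is a phase times the $q$-binomial coefficient $\binom{c}{N-1-a}_q$. This has modulus $\exp(2Nv_3/2\pi+o(N))$. ∎

### 3.3. A Wronskian

**Lemma 3.4.** *For every angle assignment $\theta$ there are colorings $m$ with $m_e/N\equiv-\theta_e/2\pi+o(1)\pmod1$ and*
$$|J(m)|\ge\exp(N\,\mathrm{Vol}(\theta)/2\pi-o(N)).$$

*Proof.* Let $U_*$ be the value of a monomial $U$ at $z_j=\bar y_j=e^{i\pi/3}$. We have $\|(U-U_*)J\|=o(\|J\|)$. By averaging, there is $m_*$ with $|J(m_*)|\ge N^{-n}\|J\|$ and $(UJ)(m_*)/J(m_*)\to U_*$ for each $U$.

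The vectors $e^{i\pi/3}\mathrm{shift}(z_j)+e^{-i\pi/3}\mathrm{shift}(y_j)$ are linearly independent. Indeed, a relation with coefficients $a_j$ gives a vector of $\mathcal L\otimes\mathbb C$ whose symplectic product with its conjugate is a nonzero multiple of $\sum|a_j|^2$. Let $\Delta\ne0$ be their determinant. Expanding it, and relabeling pairs cyclically, we may assume that the shifts of the $z_j$ are independent.

*A dual solution.* Let $z_j$ act on functions of $x\in\mathbb C^n$ by $e^{x_j}$, and $y_j$ by $x_j\mapsto x_j-\hbar$. There is a Gaussian $G=e^{Q(x)/\hbar}$ on which $\mathcal L$ has the same eigenvalues as on the delta function $\delta_{m_*}$. Here $Q$ has real Hessian and $Q(0)=0$. We choose it so that all components of $\nabla Q$ are $i\pi/3+o(1)$ at $x_j=i\pi/3$. With $\Psi$ as in Appendix A, define $Z$ on $m_*+\Lambda$ by
$$\langle Z,U\delta_{m_*}\rangle=\int_{\mathrm{Im}\,x=\alpha}\prod_j\Psi(x_j)\,(UG)(x)\,dx.$$

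Suppose that $U\delta_{m_*}$ is supported at $m$, and that an angle assignment $\theta$ satisfies
$$\theta_e=\tfrac\pi3\deg e-2\pi(m-m_*)_e/N+o(1).$$
Let $\alpha_j,\beta_j$ be its angles at pairs $0$ and $1$, and use this $\alpha$ for the contour. The $E_e$ span $\mathcal L\otimes\mathbb Q$. So at $x=t+i\alpha$, the integrand has modulus
$$\exp\Big(-\frac N{2\pi}\sum_j\big[\mathrm{Im}\,\mathrm{Li}_2(e^{t_j+i\alpha_j})-\beta_jt_j\big]+o(N)(1+|t|)\Big).$$
Each bracket is convex and proper in $t_j$, and its minimum is the volume of the $j$th tetrahedron. Hence the integral converges, does not depend on the admissible $\alpha$, and satisfies
$$|Z(m)|\le\exp(-N\,\mathrm{Vol}(\theta)/2\pi+o(N)).\tag{6}$$
Shifting the contour gives $\langle Z,P_j\,\cdot\,\rangle=0$ in this region. Near $m_*$, the maximum on the contour is a nondegenerate saddle point. Therefore $|Z(m_*)|=\exp(-Nnv_3/2\pi+o(N))$ and $\langle Z,U\delta_{m_*}\rangle/Z(m_*)\to U_*$.

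*The pairing.* Let $\chi_1,\dots,\chi_n$ be the indicator functions of coordinate half-spaces of $m_*+\Lambda$ meeting at a corner $m$. With anticommuting variables $\vartheta_j$, put $d=\sum\vartheta_j[P_j,\cdot\,]$, so that $d^2=0$. Define $W$ by
$$W\,\vartheta_1\cdots\vartheta_n=\langle Z,d\chi_1\cdots d\chi_n\,J\rangle.$$
This is a sum of boundedly many products $Z(m')J(m'')$, with bounded coefficients and $m',m''=m+O(1)$. Moving the corner one step changes $d\chi_1\cdots d\chi_n$ by $d$ of a finitely supported operator, which pairs to zero. So $W$ does not depend on the corner.

At $m_*$, rescale functions by $J$. In the limit, $J$ and $Z$ become constant and the $P_j$ have constant coefficients. Replacing the $\chi_i$ by long linear ramps shows that $W/(Z(m_*)J(m_*))\to\pm\Delta$. By Lemma 3.3, $|W|=e^{o(N)}$. Now move the corner along the segment from the regular assignment to $\theta$, and apply (6). ∎

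*Proof of Proposition 3.1.* Fix $\delta>0$, combine Lemmas 3.2 and 3.4, and reduce $m$ modulo $N$. The edges of $\mathcal K$ get colors $N-1-k_e$ with $k_e\le\delta N$. The other edges get colors at most $\delta N$, and every vertex sum is $2N-2$. Each vertex is therefore the pairing $V_N\otimes V_N\to\mathbb C$, up to a phase.

So $J(m)$ is the value of $\mathcal K$ colored $V_N$, with light strands attached as follows. Along each edge of $\mathcal K$, $k=k_e$ strands leave $V_N$ and $k$ symmetrized strands join it. This exchange is a morphism $V_N\otimes V_{k+1}\to V_2^{\otimes k}\otimes V_N$. It is determined by its value on the generator $v_0\otimes v_-^{\otimes k}$, which is a phase times $v_+^{\otimes k}\otimes v_k$. Here $v_i$ is the monomial basis of $V_N$.

An undercrossing minus a suitable phase times an overcrossing sends $v_i\otimes v_-$ to a phase times $(1-q^{i+1})\,v_+\otimes v_{i+1}$. The exchange is thus a combination of tangles in which $V_N$ stays intact, of mass at most $2^k/|(q)_k|\le(CN/k)^k$.

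Expand the symmetrizers as averages of braids and apply (P3). This writes $J(m)$ as a combination, of mass $e^{O(\delta\log(1/\delta))N}$, of values of $\phi_N$ on words of length $O(\delta N)$. Let $\delta\to0$ slowly. ∎

## 4. Covers and the upper bound

The goal of this section is:

**Proposition 4.1.** *Let $\mathcal K$ be alternating or fibered. If $\nu$ is large along a set of integers, then it is tempered along that set.*

### 4.1. A state sum

Let $H$ be the ribbon Hopf algebra of [KM], generated by $E,F,\mathsf k$ with $E^N=F^N=0$ and $\mathsf k^{4N}=1$. It is unimodular and unibalanced. Put $e=(A^2-A^{-2})E$ and $f=(A^2-A^{-2})F$. The cointegral is $\sum_j\mathsf k^je^{N-1}f^{N-1}$. The symmetrized integral $\lambda$ extracts the coefficient of one monomial $\mathsf k^je^{N-1}f^{N-1}$.

We use the following results of [CGPT]; see also [CGPV]. Consider a handlebody whose boundary carries a *blue* graph, colored by $H$-modules and having a projective edge, together with disjoint *red* circles. It has a numerical invariant with these properties.

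- It is computed by cutting along discs, inserting dual bases of invariant vectors, and using the modified trace on balls.
- A red circle can be made blue by a coupon attached to a nearby projective edge.
- It is unchanged by stabilization and by sliding edges over red circles.
- Cutting along a disc amounts to letting the cointegral act on the strands crossing its boundary. A red circle evaluates to $\lambda$ of the product of the elements acting on it.

Let $X$ be a compact 3-manifold with a blue graph $\mathcal G\subset\partial X$. Present $X$ as a handlebody, with disc boundaries $\alpha$, to which 2-handles are attached along red circles $\beta$. We obtain an invariant $Z(X,\mathcal G)$.

We also allow two ribbon graphs $\Gamma_\pm$ in the interior, possibly ending on $\mathcal G$. Push them into the handlebody and then onto its boundary, letting $\Gamma_-$ pass under, and $\Gamma_+$ over, whatever lies farther out. By naturality, this overlay respects all local relations of the outer graph. A strand can be moved across an $\alpha$-disc after cutting along it. It can be moved across a 2-handle by sliding it together with a projective edge. So $Z(X,\mathcal G;\Gamma_-,\Gamma_+)$ is again an invariant.

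**Lemma 4.2.** *Let $\mathcal G_0\subset\partial M$ be a meridian colored by the regular representation, with one coupon given by right multiplication by a suitable $\mathsf k^r$. Then*
$$|Z(M,\mathcal G_0;\Gamma_-,\Gamma_+)|=|\phi_N(\Gamma_-)\phi_N(\Gamma_+)|.$$

*Proof.* First take for $\mathcal G$ a red meridian clasped by a small circle colored $V_N$. The red meridian fills $M$ to a ball, in which the two sides of the clasp become copies of the knotted arc, one of each kind. The two kinds do not interact. The value is therefore $\phi_N(\Gamma_-)$, times the mirror of $\phi_N(\Gamma_+)$, times the modified dimension of $V_N$.

The modified trace is nondegenerate. So for graphs in a meridional annulus, $Z$ is given by inserting a fixed central element $z\in H$ and evaluating in the sphere. For the clasp, computing on the highest weight vector of $V_N$ gives $\lambda(z\mathsf k^r)$ times the modified dimension. For $\mathcal G_0$ the value is $\lambda(z\mathsf k^r)$. ∎

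**Lemma 4.3.** *Fix a diagram of $(X,\mathcal G,\Gamma_\pm)$ with $n$ points in $\alpha\cap\beta$, and with at most $\ell$ crossings on each red circle. Let $b$ and $s$ count the crossings and coupons involving $\mathcal G$ and $\Gamma_\pm$, respectively. Assume that:*

- *the edges of $\mathcal G$ are colored by $H$, and its coupons have norm at most $C^N$;*
- *$\Gamma_-$ has colors at most $k\le N/4$, and coupons of norm at most $C^k$;*
- *$\Gamma_+$ has colors $o(N)$, and coupons of norm $e^{o(N)}$.*

*Then*
$$\log|Z|\le \frac{Nnv_3}{\pi}+C(ks+Nb)+C_\ell N\sqrt{\#\beta\,(\#\alpha-\#\beta)}+o(N).$$

*Proof.* Expand the coproducts of the cointegrals and the $R$-matrices. There are polynomially many terms. Up to phases and polynomial factors, a crossing with an $\alpha$-curve receives $e^af^{a'}/((q)_a(q)_{a'})$ and a power of $\mathsf k$.

At a point of $\alpha\cap\beta$, the coefficient is at most $\exp(Nv_3/\pi+o(N))$. On $V_j$, the operators $e^a/(q)_a$ and $f^a/(q)_a$ have norm at most $C^j$. So each crossing of $\Gamma_-$ with $\alpha$, $\beta$ or $\Gamma_\pm$ costs at most $C^ke^{o(N)}$. Each crossing or coupon of $\mathcal G$ costs at most $C^N$.

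It remains to bound $\lambda$ on the monomial carried by a red circle. It vanishes unless both degrees equal $N-1+j$ for some $j\ge0$, and we have $j\le\ell N$. Normal ordering then uses $j$ commutators $[e,f]$, each of mass $O(1/N)$, chosen in at most $(N+j)^{2j}/j!$ ways. Thus
$$|\lambda|\le(C_\ell N/j)^j\le\exp(C_\ell\sqrt{Nj}).$$
Crucially, $\Gamma_-$ always passes under the red circles, so it gives them no powers of $f$. Counting $f$-degrees gives $\sum j\le N(\#\alpha-\#\beta)+o(N)$. Cauchy–Schwarz finishes the proof. ∎

### 4.2. Towers of cyclic covers

Fix an ideal triangulation of $M$. In the dual handle decomposition, make each red circle blue using a finger of $\mathcal G_0$, and cut along the faces. This expresses $Z(M)$ as a tensor network, with one tensor for each tetrahedron and bonds of dimension $N^{O(1)}$.

Let $X$ be made of $d$ copies of each truncated tetrahedron, with some faces glued as in $M$ and the others *free*. Let $\|X\|$ be the largest entry of the resulting tensor. Each entry is an invariant $Z(X,\mathcal G;\Gamma_-,\Gamma_+)$. Away from the free faces, the graphs are the lifts of those in $M$, since the closed lifts of the red circles can be made red again. Near each free face there are boundedly many additional edges and coupons, of norm at most $C^N$.

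Call $X$ *dominant* if $|Z(M)|^d\le N^{C_X}\|X\|$ for all colorings of $\Gamma_\pm$. A matrix $T$ of size $p$ satisfies
$$|\mathrm{tr}\,T|^k\le p^{k+1}\max_{i,j}|(T^k)_{ij}|.$$
Apply this with the indices on free faces fixed. It shows that if $X$ is dominant, then so is the union of $k$ consecutive sheets of any infinite cyclic cover of $X$. The proportion of free faces increases by $O(1/k)$.

**Lemma 4.4.** *Let $\mathcal K$ be alternating or fibered. There are dominant $X_0$, with arbitrarily small proportion of free faces, such that $\pi_1X_0\to\pi_1M$ factors through a free group on each component.*

*Proof.* Let $X_1$ consist of many sheets of the infinite cyclic cover of $M$. If $\mathcal K$ is fibered, take $X_0=X_1$.

Suppose $\mathcal K$ is alternating, and consider the 2-complex of the Dehn presentation. Delete the column of a meridian from the Fox matrix. The terms of the determinant are the Kauffman states, which are the perfect matchings between 2-cells and the remaining 1-cells. States of the same degree have the same sign [Kau].

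Pass to the infinite cyclic cover and contract the line formed by the lifts of the meridian. By duality for the assignment problem, we can give the cells integer levels with two properties. A 2-cell meets only 1-cells of at most its own level. The perfect matchings within a level are exactly the states of top degree.

Let $Y$ consist of the 2-cells in a long interval of levels, together with their edges. Let $Y_0$ consist of those edges lying below the interval. The Fox matrix of $(Y,Y_0)$ is block triangular, so all its perfect matchings have the same sign. Their number is therefore the order of $\mathsf G=H_1(Y,Y_0)$.

We now use an argument from [FJR]. For a nontrivial character $\chi$ of $\mathsf G$, the vector $(\chi(x)-1)_x$ lies in the kernel of the twisted Fox matrix. So the Fox determinant in $\mathbb Z[\mathsf G]$ is $\pm\sum_{h\in\mathsf G}h$, and distinct matchings have distinct monomials in $H_1(Y)$.

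The group $H_1(Y)$ is torsion-free. Indeed, $H_2(Y;\mathbb F_p)$ injects into the second homology of the infinite cyclic cover, which vanishes because the Alexander polynomial is nonzero modulo $p$. Hence a generic class in $H^1(Y;\mathbb Z)$ has a unique matching of greatest weight.

Assign levels in the corresponding cover of $Y$ as before. Each level has a unique perfect matching, and so is triangular. Every finite subcomplex of this cover therefore collapses to a graph. For $Y$ large enough, $\pi_1X_1\to\pi_1M$ factors through $\pi_1Y$. Let $X_0$ consist of many sheets of the induced cover of $X_1$. ∎

### 4.3. Almost regular triangulations

*Proof of Proposition 4.1.* *Step 1: a random triangulation of $\mathbb H^3$.* Take the tiling by regular ideal tetrahedra. Reduction modulo $\sqrt{-3}$ colors its vertices by $\mathbb P^1(\mathbb F_3)$, and each tetrahedron has all four colors. Call two colors $+$ and two $-$.

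Fix an integer $T$. At each ideal vertex, placed at $\infty$ above the Eisenstein lattice, choose nested tilings of the plane by lattice rhombi of sides $2^jT$, $j\ge0$, uniformly at random. Cut the horoball of height $T$ into the boxes $\text{rhombus}\times[2^jT,2^{j+1}T]$. Triangulate each box by coning from the centers of its non-triangular faces and from its own center.

Merge each truncated tetrahedron with the four cones on its truncation triangles, and forget the lattice points inside rhombi. If these triangles miss the boundaries of the rhombi, the merged cell is a simplex. Call it *good*, and give its vertices the signs of the ideal vertices. Subdivide the other merged cells by coning, and give the remaining vertices the sign $+$.

We obtain a space $\Omega$ of signed triangulations with an isometry-invariant probability measure. Nearby points of $\Omega$ agree on large balls, up to a small isometry. Good simplices have density at most $1/v_3$, and the others have density $O(1/T)$.

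Make the rose $\Gamma$ piecewise geodesic, and let $s(\sigma)$ count the segments of its lift meeting a simplex $\sigma$. A simplex is covered by sets $Q_j$, boundedly many for each $j\ge0$, where $Q_j$ lies within $2^{-j}$ of a segment of bounded length. A random translate of $Q_j$ meets the lift of $\Gamma$ with probability $O(2^{-j})$, and then in boundedly many segments. By Minkowski's inequality,
$$\mathbb E\,s(\sigma)^2\le C\quad\text{uniformly in }T.\tag{7}$$

Next truncate the cusp of $M$ so deeply that the meridian is very short, depending on $T$. Per copy of $M$, the expected number of simplices meeting $\partial M$ is then as small as we wish. So is the expected number of incidences between simplices and lifts of $\mathcal G_0$.

*Step 2: transfer to a dominant manifold.* Take $X_0$ from Lemma 4.4, and a map from $X_0$ to a rose realizing the factorization. Cut $X_0$ along the preimages of the midpoints of the petals. The resulting block maps to $\mathbb H^3$, and its walls are paired by elements $g_i\in\pi_1M$.

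Partition $\Omega$ finely and approximate the measures of the sets $\Omega_a\cap g_i^{-1}\Omega_b$ by rationals. This gives a finite, nearly equidistributed family in $\Omega$, with permutations that approximate the $g_i$ on most of its members. Let $\mathsf S$ be the finite group they generate.

We claim that the resulting $\mathsf S$-bundle on the rose becomes trivial, outside an arbitrarily small proportion of edges, on a tower of cyclic covers. In a cover with edges labeled by $\mathsf S$, let $h\ne1$ be the commonest nontrivial label. Take the cyclic cover dual to the edges labeled $h$, of large degree divisible by $|\mathsf S|$. Changing the trivialization by $h^j$ on sheet $j$ removes these labels and conjugates the others. The proportion of nontrivial labels is multiplied by at most $1-1/|\mathsf S|$, and the claim follows by repetition.

Pull the tower back to $X_0$, cutting once at each stage as in §4.2. We get a dominant $X$ with few free faces. Its blocks carry nearly equidistributed points of $\Omega$, which nearly match across most walls. Small isotopies make the triangulations match there.

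We discard a set of small measure from $\Omega$, so that the remaining triangulations form a compact set, transverse to the fixed data. Let $\epsilon'$ be the proportion of tetrahedra of $X$ near free faces, mismatched walls or discarded labels. We extend the triangulation over these with boundedly many simplices each, and subdivide along $\partial X$. The bound depends on $T$ and the cusp depth, but $\epsilon'$ can be made arbitrarily small afterwards.

*Step 3: the diagram.* Give the boundary vertices the sign $-$. The simplices with all vertices $+$, together with the duals of the interior simplices with all vertices $-$, form a handle decomposition of $X$. A 2-handle passes over a 1-handle once for each tetrahedron with signs $++--$, and three times for each triangle of constant sign. Cancel the extra 0-handles and the 3-handles along spanning forests.

Given $\epsilon>0$, choose $T$, the cusp depth and $\epsilon'$ in that order. Then
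$$n\le(\mathrm{Vol}(M)/v_3+\epsilon)\,d,\qquad b\le\epsilon d.$$
The number $\#\alpha-\#\beta$ is at most a constant times the number of free faces. So the square root term in Lemma 4.3 is at most $\epsilon Nd$.

The simplices of Step 1 lie in finitely many semialgebraic families, with $T$ as a parameter. By semialgebraic triviality, the segments in $\sigma$ contribute at most $Cs(\sigma)^2$ crossings to the diagram. By (7), $s\le Cd$ with $C$ independent of $\epsilon$.

Dominance and Lemmas 4.2 and 4.3 now give
$$\log|\phi_N(\Gamma_-)\phi_N(\Gamma_+)|\le2N\mathfrak v+Ck+C\epsilon N+o(N).$$
Since $\nu$ is large, (P3) provides $\Gamma_+$ with $|\phi_N(\Gamma_+)|\ge e^{N\mathfrak v-o(N)}$. Divide, let $\epsilon\to0$, and use (P3) again. ∎

## 5. Localization at the geometric representation

We now show that only $\rho$ contributes at the maximal rate. Here $\mathcal K$ is any hyperbolic knot.

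### 5.1. Negligible insertions

For a region $R$ of the closed braid, let $c_R\in\mathcal A$ be the upper diagonal entry of the monodromy around the strands to its left. After scaling, it acts on the basis $v_{i_1}\otimes v_{i_2}\otimes\cdots$ at that height as $q^{-w_R}$, where $w_R$ is the sum of the indices to the left. We regard a polynomial in the $c_R$ as an element of $\mathcal A$ by ordering its factors by height.

Choose $\beta$ so that the $c_R$ generate the weight zero functions on $\mathcal R$. To do so, stabilize until each original meridian occurs twice among the strands. Then insert cancelling pairs of braids that bring each ordered pair of meridians to the first two positions.

Assume $\nu$ is tempered along a set of integers. Call $a\in\mathcal A$ *negligible* if there is $B$ such that, for every $\eta>0$, there is $\delta>0$ with
$$|\nu_N(w)|\le e^{o(N)}\eta^{l}B^{|w|}$$
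for all words of length at most $\delta N$ containing the letter $a$ exactly $l$ times.

**Lemma 5.1.** *The negligible elements are the preimage of a radical ideal of $\mathcal O$, whose zero set is a conjugation-invariant subset of $\mathcal R$. A polynomial $P(c)$ is negligible if and only if the defining estimate holds for the ordered polynomials $P^lc^m$, with $|w|$ read as $l+|m|$.*

*Proof.* By expanding words, the negligible elements form an ideal containing $\hbar$. Applying (P2) $l/2$ times gains a factor $(C\delta)^{l/2}$, so it contains the relators.

Suppose $l$ copies of a negligible element are spelled out in letters and scattered through a word. Gather $l/2$ of them, one at a time. By (P2), each attempt gives a main term and an error of mass $O(\delta)$ that spoils at most one other copy. The terms with $j$ errors have mass at most $C^l\delta^j$ and contain at least $l/2-2j$ gathered copies. So the estimate also holds for scattered copies. This proves that the ideal is radical, and proves the "only if" statement.

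Conversely, suppose the estimate holds for the $P^lc^m$. Take a word of weight zero containing $l$ copies of $P$; other weights are killed by $\phi_N$. Sort it by repeating the following step. Take an unsorted letter of weight zero, or bring together two of opposite weights. Rewrite it as an ordered polynomial in the $c_R$, plus multiples of relators and of $\hbar$, and move the $c_R$ into place.

The main term has bounded mass and fewer unsorted letters. The error has mass $O(\delta)$, creates boundedly many letters, and spoils at most two copies of $P$. Stop when the word is sorted or $l/4$ errors have occurred. This takes $O(|w|)$ steps. Sorted terms retain at least $l/2$ copies of $P$, and the others carry $(C\delta)^{l/4}$.

Finally, $\phi_N$ is invariant under the $q$-exponential of $tE$. On a word of length at most $\delta N$, this acts as a product of one operator for each letter. Each is $\exp(tE)$ on that letter up to $O(\delta)$, in any fixed tensor product norm. Use a norm in which $a$ has size $\eta$ and the other letters have size $B$. It follows that the ideal is preserved by $\exp(tE)$, and likewise by $\exp(tF)$. ∎

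### 5.2. Changing the level

Let $\tau=N+\alpha$, with $\alpha$ real and small, and put $q=e^{2\pi i/\tau}$ and $t=q^{1-N}$. Up to a phase, the quantum trace of $\beta P(c)$ is
$$\Phi_{N,\alpha}(P)=\sum_w\mathcal F_N(w)P(q^{-w}).$$
Here $w\in\mathbb Z^d$ labels the regions other than the leftmost. The term $\mathcal F_N$ is a pivotal factor $q^{\pm w_{\rm right}}$ times the crossing weights. For indices $(i,j)$ below and $(i',j')$ above, a positive crossing has weight
$$(tq^j)^{j'}\binom{i}{j'}_q(tq^j;q)_{i-j'}.$$
For a negative crossing, exchange left and right and invert $q$ and $t$. These are the usual $R$-matrices, after removing factors that cancel in a closed braid.

The sum makes sense for all Laurent monomials $c^m$. Both it and its $\alpha$-derivative are at most $C^N(1+|m|)$. For polynomials of degree at most $\delta N$, it vanishes at $\alpha=0$, and its derivative there is $\phi_N(P)$ times a factor of modulus $1+o(1)$ independent of $P$.

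**Lemma 5.2.** *Put $\omega=1+1/\tau$. There is an entire function $\kappa(y)$ on $\mathbb C^d$, depending smoothly on $(1/\tau,\alpha)$ near $0$, such that*
$$\Phi_{N+1,\alpha}(P)=\Phi_{N,\alpha}(\mathsf TP),\qquad(\mathsf TP)(c)=\sum_{e^{2\pi iy}=c}\kappa(y)\,P(e^{2\pi iy/\omega}).$$
*The function $\kappa$ and its parameter derivatives decay faster than exponentially in every tube around $\mathbb R^d$, uniformly in the parameters.*

*Proof.* The term $\mathcal F_N(w)$ is an integral quadratic power of $q$, times factorials $(q^{\pm1})_\ell^{\pm1}$. Each $\ell$ is an index $i$, a complementary index $N-1-i$, or a jump such as $i-j'$. The states are the $w$ for which all such forms are nonnegative. By Appendix A, for irrational $\alpha$,
$$\mathcal F_{N+1}(w')=S(y)\,\mathcal F_N(w),\qquad y=w'-\omega w,$$
where $S$ is a Gaussian times factors $s_\pm(y_\ell)^{\pm1}$. Let $\mathcal D$ be the union of the hyperplanes on which some $s_\pm(y_\ell)$ has a zero or a pole. If exactly one of $w,w'$ is a state, then $y\in\mathcal D$.

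It therefore suffices to find a rapidly decaying entire $p$ with $\sum_wp(y-\omega w)=1$, such that $p$ and $pS$ vanish on $\mathcal D$. Then $\kappa=pS$ works, and continuity extends the identity to all $\alpha$.

Let $u$ be $\exp(-\sum y_R^4)$ times a high power of $\prod_\ell\Gamma_2(y_\ell+1)^{-1}\Gamma_2(\omega-y_\ell)^{-1}$. It has the required decay and vanishing, and it has no other zeros.

Up to signs and constants, the forms $\ell$ are the flows on the edges of a directed graph, and $\mathbb Z^d$ is its lattice of circulations. Any real circulation can be rounded to an integral one, changing each flow by less than $1$. By compactness the margin is uniform. So for parameters near $0$, every $y$ has an $\omega\mathbb Z^d$-translate outside $\mathcal D$.

Consider the periodizations of $uh$, for entire $h=O(e^{|y|^2})$. They have no common zero on the Stein manifold $(\mathbb C^*)^d\times\{\text{small complex parameters}\}$. Neither do finitely many generic ones. By Cartan's Theorem B, a combination of them with holomorphic periodic coefficients equals $1$. The same combination of the functions $uh$ is $p$. ∎

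Let $\gamma(c)=\sum_{e^{2\pi iy}=c}\kappa(y)$, taken at $1/\tau=\alpha=0$.

**Lemma 5.3.** *For one choice of orientation, $|\gamma(c(\rho'))|=e^{\mathrm{Vol}(\rho')/2\pi}$ for every $\rho'\in\mathcal R$ with all $c_R(\rho')\ne0$.*

*Proof.* By continuity, we may take $\rho'$ to be a generic conjugate of a noncentral representation. Let $L,R,B,T$ be the regions to the left of, to the right of, below and above a crossing. Put $\Delta=c_Bc_T-c_Lc_R$. For each segment, let $\mathsf d$ be the value of $c$ on its right minus the value on its left.

At a positive crossing, raising $y_B$ by one multiplies $S$ by $\mathsf d_{BL}\mathsf d_{BR}/\Delta$. Raising $y_L$ multiplies it by $\Delta/(\mathsf d_{BL}\mathsf d_{TL})$. The factors for $T$ and $R$ are analogous, and a negative crossing gives the reciprocals.

Write each meridian as $-(1+a\langle a,\cdot\rangle)$. Then $\mathsf d$ factors as $ux$, where the covector of the matrix entry gives $u$ and its vector gives $x$. At a crossing, one strand preserves $u$ and the other preserves $x$. The Plücker relation gives $\Delta=u^2x^2$ in terms of the preserved values.

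Each factor above is thus the ratio of $x/u$ on two consecutive sides of the region, and the product around a region is $1$. So $S$ is constant on the fiber over $c(\rho')$, and $\gamma=S$ there. By (10), the terms of $\log|S|$ linear in $\mathrm{Re}\,y$ cancel, leaving
$$2\pi\log|\gamma|=\sum_{\rm crossings}\pm\Big[D\big(\tfrac{c_B}{c_R}\big)+D\big(\tfrac{c_T}{c_R}\big)+D\big(\tfrac{c_Lc_R}{c_Bc_T}\big)-D\big(\tfrac{c_L}{c_B}\big)-D\big(\tfrac{c_L}{c_T}\big)\Big].$$
This is the volume of $\rho'$, computed from the five-term triangulation [Cho]. ∎

Volume is constant on each component of $\mathcal R$, and it attains $\mathrm{Vol}(M)$ only on the orbit of $\rho$ [Fra]. So $|\gamma|\le\theta e^{\mathfrak v}$ at all other representations, for some $\theta<1$.

### 5.3. Localization

Let $\mathfrak p\subset\mathcal O$ be the ideal of the orbit of $\rho$.

**Proposition 5.4.** *(a) If $\nu$ is tempered along the primes, it is large along all integers.*

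*(b) If $\nu$ is tempered along all integers, every element of $\mathfrak p$ is negligible.*

*Proof.* We have $\mathsf Tc^m=c^m\gamma_m(c)$, where $\gamma_m=\gamma+O((|m|+1)/N)$ on compact subsets of $(\mathbb C^*)^d$. Its Laurent coefficients therefore decay faster than any exponential, uniformly for $|m|\le N$.

Suppose all exponents of a polynomial are at least $\epsilon N$, with $\epsilon>0$ fixed. The terms of $\mathsf T$ that change an exponent by a fixed fraction of $\epsilon N$ then contribute less than $e^{-KN}$, for every $K$. We discard them without further comment. The other terms are polynomials, on which $\Phi_{N,0}$ vanishes. So differentiating Lemma 5.2 in $\alpha$ expresses $\phi_{N+1}(P)$ as $\phi_N(\mathsf TP)$, up to a factor of modulus $1+o(1)$.

(a) Suppose not. Then there are $c_0,\delta>0$ and infinitely many $N$ with $|\nu_N(w)|\le e^{-c_0N}$ for $|w|\le\delta N$. Let $N'=N+o(N)$ be the next prime. Take a monomial of degree at most $\delta N/2$ with all exponents at least $\epsilon N$, and apply $\mathsf T$ to it $N'-N$ times. For any fixed exponential weight on the displacement, the weighted mass grows by $e^{o(N)}$. Hence $|\nu_{N'}(c^m)|\le e^{-c_0N/2}$.

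For powers $l=o(N)$, the estimate of Lemma 5.1 follows from temperedness. So $\prod c_R$ is negligible along these primes. But every representation has a conjugate with $\prod c_R\ne0$. The zero set in Lemma 5.1 is therefore empty, and $1$ is negligible. This contradicts Proposition 3.1.

(b) Let $Y$ and $Y_0$ be the Zariski closures of the images under $c$ of $\mathcal R$ and of the orbit of $\rho$. Within $(\mathbb C^*)^d$, we have $|\gamma|=e^{\mathfrak v}$ on $Y_0$ and $|\gamma|\le\theta e^{\mathfrak v}$ on $Y\setminus Y_0$. In particular, no other representation maps into $Y_0\cap(\mathbb C^*)^d$. By Lemma 5.1, it suffices to prove that $h\prod c_R$ is negligible for each polynomial $h$ vanishing on $Y_0$.

Put $u=(c,h)$, and let $r=(r_i)$ generate the ideal of $Y$. The $r_i$ are negligible. So there is $B$ such that, for every $\eta'>0$ and all sufficiently small $\delta$,
$$|\nu_N(u^xr^l)|\le e^{o(N)}B^{|x|}\eta'^{|l|}\qquad(x,l\ge0,\ |x|+|l|\le\delta N).\tag{8}$$

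Fix a large $K$. Consider Laurent series in independent variables $u$, which are power series in $r$, with the $\ell^1$ norm of weight $e^{K|x|}\eta^{|l|}$. Take the quotient by the closed ideal expressing $h$ and $r$ in terms of $c$. Its spectrum is $\{e^{-K}\le|u_i|\le e^K,\ |r_i|\le\eta\}$.

For small $\eta$, we have $|\gamma|<e^{\mathfrak v}$ on this set. By the spectral radius formula, some power $(e^{-\mathfrak v}\gamma)^j$ has a representative of norm less than $1/4$. By density, we may take it to differ from that power by a Laurent polynomial in the algebraic ideal.

In $\mathsf T(u^xr^l)$, each factor $h$ or $r_i$ is perturbed by $O(|y|e^{C|y|/N}/N)$. Expanding binomially gives $\mathsf T(u^xr^l)=u^xr^l(\gamma+\text{error})$, with an error of weighted norm $O(\delta)+o(1)$. So for small $\delta$, we can rewrite $\nu_N(u^xr^l)$ in terms of $\nu_{N-j}$ while halving the weighted mass.

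Let all coordinates of $x_0$ be at least $k$, where $k\ge\epsilon N$ and $|x_0|/N$ is small. Start from $u^{x_0}$, use the weight $e^{K|x-x_0|}\eta^{|l|}$, and repeat the rewriting at most $Kk$ times. Stop rewriting a term once $|x-x_0|\ge k/2$ or $|l|\ge k$.

The terms never stopped have weighted mass at most $2^{-Kk}$. For the stopped terms, apply (8) with $\eta'=e^{-K}\eta$. Together these give
$$|\nu_N(u^{x_0})|\le e^{o(N)}B^{|x_0|}e^{-(K-\log B)k/2}.$$
As $K$ is arbitrary and $B$ is fixed, Lemma 5.1 applies. ∎

## 6. The length conjecture for alternating and fibered knots

It remains to turn the exponential estimates into an asymptotic expansion.

**Theorem 6.1.** *Let $\mathcal K$ be a hyperbolic knot satisfying (2) along all integers. Then $|\phi_N(\emptyset)|=e^{N\mathfrak v+o(N)}$, and $\phi_N(L)/\phi_N(\emptyset)$ is asymptotic to $\psi_{\mathcal T}(L)$ for every framed link $L\subset M$.*

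*Proof.* By Proposition 5.4, $\nu$ is large and $\mathfrak p$ is negligible. The orbit of $\rho$ is closed and isomorphic to $\mathrm{SO}_3(\mathbb C)$. Choose nine letters $y$ whose classes in $\mathcal O$ extend its matrix entries equivariantly. Choose letters $x$ whose classes generate $\mathfrak p$, such that the $x$ and $y$ together generate $\mathcal A$. We use two reductions.

*First reduction.* Infinitesimal rigidity says that $\mathfrak p$ is generated by $\mathfrak p^2$ and the relators. Let $w$ have length $k$ and contain $i\ge1$ letters $x$. By (P2), it is equal under $\phi_N$ to the sum of:

- a combination of bounded mass of words with more than $i$ letters $x$;
- a combination of mass $O(k/N)$ of words with at least $i-2$ letters $x$.

*Second reduction.* Let $w$ consist of $k\ge1$ letters $y$. On the orbit, the classical Casimir operator sends $y$ to $2y$, and $yy'$ to $6yy'$ plus an affine function of the $y$. By the Leibniz rule, it sends $w$ to $k(k+1)w$ plus shorter words of mass $O(k^2)$. Since $\phi_N$ is invariant, $w$ is equal under $\phi_N$ to the sum of:

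- a combination of bounded mass of shorter words in the $y$;
- a combination of bounded mass of words containing an $x$;
- an error of mass $O(k/N)$.

In both reductions, the length grows by at most a constant $C_1$.

Give $x$ the weight $\eta$ and $y$ the weight $B$, and extend multiplicatively to words. Choose $B$ large, then $\eta$ small, then $\delta$ small. For $k\le\delta N$, each reduction replaces $w$ by a combination of at most half its weight. The maximum of $|\nu_N(w)|/\mathrm{weight}(w)$ over $|w|\le\delta N$ is therefore attained at the empty word, or at a word longer than $\delta N-C_1$.

On these long words the ratio is exponentially small, because $\nu$ is tempered and the letters $x$ are negligible. The maximum is at least $e^{-o(N)}$, because $\nu$ is large. Hence
$$|\nu_N(1)|=e^{o(N)},\qquad|\phi_N(w)|\le\mathrm{weight}(w)\,|\phi_N(1)|.\tag{9}$$
The first statement is the volume conjecture.

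Fix $K$. Repeat the argument on words of length at most $\log^2N$, multiplying the weight of a word with $i$ letters $x$ by $2^{|w|}N^{-\min(i,K)/3}$. The reductions still contract, since $N^{2/3}\log^2N/N\to0$. By (9), the maximum is not attained at the longest words. So for each fixed word with $i$ letters $x$,
$$\phi_N(w)/\phi_N(1)=O(N^{-i/3}).$$

Give $x$ degree $1$, $y$ degree $0$, and $\hbar$ degree $3$. The first reduction raises the degree, and the second raises it or shortens the word. Neither depends on $N$. So every element of $\mathcal A$ is equal, under all $\phi_N$, to a polynomial in $\hbar$ plus terms of arbitrarily high degree. Thus $\phi_N(L)/\phi_N(\emptyset)$ has an asymptotic expansion $\psi(L)$.

The map $\psi$ is a functional on $\mathrm{Sk}(M)$, and $\psi(\mu^j)=2^j$. A marked knot lies in $\mathfrak p$. Crossing changes turn any link into a product of its components, with errors of higher degree as in Lemma 2.2. So $\psi=O(\hbar^{k/3})$ on links with $k$ marks. By Lemma 2.2, $\psi=\psi_{\mathcal T}$. ∎

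**Theorem 6.2.** *The conclusions of Theorem 6.1 hold for every hyperbolic knot that is alternating or fibered. In particular, if $L$ has $0$-framed components $\gamma_1,\dots,\gamma_r$, then*
$$\lim_{N\to\infty}\frac{\phi_N(L)}{\phi_N(\emptyset)}=\prod_i\big(-\mathrm{tr}\,\rho(\gamma_i)\big)=\pm\prod_i2\cosh\tfrac12\ell_{\mathbb C}(\gamma_i).$$

*Proof.* By Propositions 3.1 and 4.1, $\nu$ is tempered along the primes. By Proposition 5.4(a), it is large along all integers. By Proposition 4.1 again, it is tempered along all integers, and Theorem 6.1 applies. ∎

## 7. The remaining knots

The hypothesis on $\mathcal K$ was used only in Lemma 4.4. Its proof applies to any diagram whose Kauffman states of top degree all have the same sign. We do not know a substitute in general, and we propose:

**Conjecture 7.1.** *Every hyperbolic knot satisfies (2) along all integers.*

By Theorem 6.1, this would give the length conjecture for all hyperbolic knots. We have not treated the case where $\mathcal K$ is a link, the Dehn-filled state integrals of [PR], or the phase of $\phi_N(\emptyset)$.

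## Appendix A. Conventions on the quantum dilogarithm

We use Faddeev's function in two normalizations; see [AK] for its properties.

The function $\Psi$ is holomorphic on $0<\mathrm{Im}\,x<2\pi$ and satisfies $\Psi(x+\hbar)=(1-e^x)\Psi(x)$. On closed substrips,
$$\log\Psi(x)=-\mathrm{Li}_2(e^x)/\hbar+O(1+|x|),$$
and there is a locally uniform expansion in $\hbar$.

The function $s_+(y)$ is a Gaussian times $\Gamma_2(y+1)/\Gamma_2(\omega-y)$, where $\Gamma_2$ is Barnes' double gamma function with periods $1,\omega$. It is normalized by $s_+(0)=1$ and
$$s_+(y+1)=(1-e^{-2\pi i(y+1)/\omega})\,s_+(y),\qquad s_+(y+\omega)=(1-e^{-2\pi iy})\,s_+(y).$$
Define $s_-$ by changing the sign of $i$. Let $q=e^{2\pi i/\tau}$, $q'=e^{2\pi i/(\tau+1)}$ and $\omega=1+1/\tau$. By induction on $\ell$ and $\ell'$,
$$(q'^{\pm1})_{\ell'}/(q^{\pm1})_\ell=s_\pm(\ell'-\omega\ell).$$
For an integer-valued quadratic form $Q$, direct expansion gives
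$$q'^{Q(w')}/q^{Q(w)}=e^{-2\pi iQ(w'-\omega w)/\omega}.$$
Linear terms are covered by treating $N-1$ and $1$ as additional variables.

At $\omega=1$, the two functional equations give $s_+'/s_+=2\pi iy/(e^{2\pi iy}-1)$. With $z=e^{-2\pi iy}$, integration yields
$$\log|s_\pm(y)|=-D(z)/2\pi+\mathrm{Re}(y)\log|1-z^{\pm1}|.\tag{10}$$
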